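\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bL}{\mathbf L}
\newcommand{\sF}{\mathcal F}
\newcommand{\oY}{\overline Y}
\newcommand{\oF}{\overline{\mathcal F}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\MLdeg}{MLdeg}

\title[Logarithmic characteristic cycles]{Logarithmic characteristic cycles and Chern classes in positive characteristic}
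\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a logarithmic characteristic cycle for every constructible \'etale sheaf on the complement of a simple normal crossing divisor in characteristic $p$, with no hypothesis on the ramification. Its Gysin pullback to the cotangent bundle is the class of the characteristic cycle of the direct image. This extends the Chern class formula of Maxim, Rodriguez, Wang and Wu to positive characteristic. The zero-dimensional part of the formula, and hence the logarithmic index formula, always holds. The whole formula holds under a dimension condition that is automatic over $\mathbb C$. Without that condition it can fail for every effective choice of logarithmic cycle.
\end{abstract}

\maketitle

\section{Introduction}

Over the complex numbers, the Euler characteristic of a constructible sheaf on an open variety is an intersection number in the logarithmic cotangent bundle of a compactification \cite{WZ}. This accounts for the Gauss--Bonnet formula on tori \cite{FK}, and for Huh's theorem that the maximum likelihood (ML) degree of a smooth very affine variety is a signed Euler characteristic \cite{Huh}. Maxim, Rodriguez, Wang and Wu \cite{MRWW} refined the index formula to an identity of Chern classes, from which they deduced the Huh--Sturmfels involution conjecture. Our goal is to extend their main theorem to positive characteristic, where wild ramification intervenes.

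\medskip

Let $X$ be a smooth variety of dimension $n$ over an algebraically closed field $k$, let $D$ be a simple normal crossing divisor, and write $j\colon U=X\setminus D\hookrightarrow X$. Let
\[
\phi\colon T^*X\longrightarrow T^*(X,D)
\]
be the natural map to the logarithmic cotangent bundle. A conic $n$-cycle $C$ in a rank $n$ bundle $E$ on $X$ has Chern classes $c_i^E(C)\in A_i(X)$, recalled in Section \ref{ss:chern}. For $k=\mathbb C$ and a constructible complex $\sF$ on $U$, \cite[Theorem 1.1]{MRWW} asserts that
\begin{equation}\label{eq:MRWW}
c_*^{T^*(X,D)}\big(\overline{CC(\sF)}\big)=c_*^{T^*X}\big(CC(Rj_*\sF)\big),
\end{equation}
where the closure is taken in $T^*(X,D)$. The proof uses work of Ginsburg \cite{Gin} to show that the inverse image of $\overline{CC(\sF)}$ under $\phi$ has dimension $n$ and, as a cycle, equals $CC(Rj_*\sF)$.

From now on $k$ has characteristic $p>0$, sheaves have coefficients in a finite field $\Lambda$ of characteristic $\ell\ne p$, and $CC$ is Saito's characteristic cycle \cite{S17}. Then \eqref{eq:MRWW} fails already for curves, because its left side does not see Swan conductors. Components lying over $D$ must be added to the closure. We construct them for all sheaves.

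\begin{theorem}\label{thm:main}
To every $\sF\in D^b_c(U,\Lambda)$ there is canonically attached a conic $n$-cycle $CC^{\log}(\sF)$ in $T^*(X,D)$, with rational coefficients, having the following properties.
\begin{enumerate}[\rm(1)]
\item It is additive in $\sF$, commutes with \'etale pullback, and restricts to $CC(\sF)$ over $U$. It is effective if $\sF$ is perverse.
\item Let $\Theta\subset T^*X$ be the inverse image under $\phi$ of the union of the supports of the cycles $CC^{\log}({}^pH^i\sF)$. Then $CC(Rj_*\sF)$ and $CC(j_!\sF)$ are supported on $\Theta$, and
\[
CC(Rj_*\sF)=CC(j_!\sF)=\phi^!\,CC^{\log}(\sF)\quad\text{in } A_n(\Theta)_{\mathbb Q}.
\]
\item The equality
\begin{equation}\label{eq:main}
c_i^{T^*(X,D)}\big(CC^{\log}(\sF)\big)=c_i^{T^*X}\big(CC(Rj_*\sF)\big)\in A_i(X)_{\mathbb Q}
\end{equation}
always holds for $i=0$. If $\dim\Theta\le n$, then {\rm(2)} is an equality of cycles and \eqref{eq:main} holds for all $i$.
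\end{enumerate}
\end{theorem}

\begin{remark}
Logarithmic characteristic cycles were defined by Kato \cite{Kato} for rank one local systems that are clean or live on a surface, and by Saito \cite{S09} for local systems of any rank under hypotheses of cleanliness type; see also \cite{AS}. Yatagawa compared the pullbacks of such cycles with $CC(j_!\sF)$ in rank one, on surfaces \cite{Y1} and in codimension two \cite{Y2}, and statement (2) has the form of her comparison. For arbitrary local systems, Kato and Saito \cite{KS} obtained an index formula in terms of a zero-cycle class. We know of no earlier construction of a cycle in $T^*(X,D)$ for a general local system, or for a general constructible complex.
\end{remark}

One would like \eqref{eq:main} to hold for all $i$ with no condition. This is impossible, however the logarithmic cycle is defined, as long as it is effective for perverse sheaves.

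\begin{theorem}\label{thm:sharp}
Let $X=\bP^3$ and $U=\Gm^3$. Let $Z\subset U$ be the subtorus $x_3=(x_1/x_2)^p$, and let $\sF=\Lambda_Z[2]$. Then
\[
c_1^{T^*X}\big(CC(Rj_*\sF)\big)=(1-p)[\bP^1],
\]
and no effective conic $3$-cycle in $T^*(X,D)$ has this class as its $c_1$.
\end{theorem}

The case $i=0$ of \eqref{eq:main} gives the index theorem of \cite{WZ} in positive characteristic, and identifies the correction to Huh's theorem.

\begin{corollary}\label{cor:index}
If $X$ is proper, then for every $\sF\in D^b_c(U,\Lambda)$,
\[
\chi(U,\sF)=\chi_c(U,\sF)=\big(CC^{\log}(\sF)\cdot X\big)_{T^*(X,D)} .
\]
In particular, let $Z\subset U=\Gm^n$ be a smooth closed subvariety of dimension $d$, and take $X=\bP^n$, so that $T^*(X,D)=\bP^n\times \bA^n$. Then
\[
(-1)^d\chi(Z)=\MLdeg(Z)+w(Z),
\]
where $\MLdeg(Z)$ is the degree of $T^*_ZU\to\bA^n$, and $w(Z)\ge0$ is the degree over $\bA^n$ of the part of $CC^{\log}(\Lambda_Z[d])$ lying over $D$.
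\end{corollary}

The construction of $CC^{\log}$ is explicit. If $x_i$ are local equations of the components of $D$, substitute $x_i=z_i^mu_i$ with $u_i$ invertible and $p\mid m$. Then $d\log x_i=d\log u_i$, so logarithmic forms on $X$ become regular forms on the resulting smooth variety $Y$. We prove that, after blowing up strata of $D$ and making $m$ sufficiently divisible, the ordinary characteristic cycle of the middle extension of a perverse sheaf $\sF$ to $Y$ consists entirely of such forms. It therefore descends to the logarithmic cotangent bundle.

The variety $Y$ is the standard presentation of a root stack \cite{Cad}, and the substitution $x=z^mu$ is familiar from the logarithmic ramification theory of Abbes and Saito. Our key step, Theorem \ref{thm:trans}, is a version over toric bases of Saito's potential transversality theorem over curves \cite{S21}. It uses Radon transforms in the manner of Beilinson \cite{Be}; for singular supports in families, see also \cite{HY}. Statement (2) is then proved by deformation to the normal cone. Besides published results, we use the proper pushforward formula from Abe's preprint \cite{Abe}, stated below as Theorem \ref{thm:Abe}.

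Section \ref{sec:prelim} recalls the tools and proves a base change formula. Potential transversality is established in Section \ref{sec:trans}, and Theorem \ref{thm:main} in Section \ref{sec:root}. Section \ref{sec:app} contains the proofs of Corollary \ref{cor:index} and Theorem \ref{thm:sharp}, together with examples.

\medskip

Schemes are separated and of finite type over $k$ unless they are visibly otherwise, and smooth ones are equidimensional. In the rest of the paper, cycles and Chow groups have rational coefficients. We write $|C|$ for the support of a cycle $C$, and we use the refined Gysin maps of \cite[Chapters 6 and 8]{Ful}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Singular supports. Characteristic cycles}

Let $h\colon Y'\to Y$ be a morphism of smooth varieties, with differential $dh\colon Y'\times_YT^*Y\to T^*Y'$ and projection $\pr\colon Y'\times_YT^*Y\to T^*Y$. For closed conic subsets $C\subset T^*Y$ and $C'\subset T^*Y'$, put
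\[
h^\circ C=dh(\pr^{-1}C),\qquad h_\circ C'=\pr(dh^{-1}C').
\]
We call $h$ \emph{noncharacteristic} for $C$ if $dh$ kills no nonzero covector of $\pr^{-1}C$. The \emph{constituents} of a constructible complex $A$ are the simple subquotients of its perverse cohomology sheaves. We need the following results of Beilinson \cite{Be} and Saito \cite{S17,S17b}; see especially \cite[Theorems 1.3, 1.4]{Be} and \cite[Theorems 5.9, 7.6, Proposition 5.14]{S17}.

\begin{enumerate}[(S1)]
\item For $A$ on $Y$, the singular support $SS(A)$ is closed, conic and of pure dimension $\dim Y$. It is the union of the singular supports of the constituents of $A$. The cycle $CC(A)$ is additive, and is unchanged by Verdier duality and by enlarging $\Lambda$. If $A$ is perverse, then $CC(A)$ is effective with support $SS(A)$.
\item If $h$ is proper, then $SS(Rh_*A')\subset h_\circ SS(A')$. If $h$ is a closed embedding, then $SS(h_*A')$ and $CC(h_*A')$ are the inverse images of $SS(A')$ and $CC(A')$ under $dh$.
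\item If $h$ is noncharacteristic for $SS(A)$, then $SS(h^*A)\subset h^\circ SS(A)$, with equality when $h$ is smooth. If in addition $\dim \pr^{-1}SS(A)\le\dim Y'$, as happens when $h$ is flat, then $CC(h^*A[\dim Y'-\dim Y])=dh_*h^!CC(A)$.
\item Let $g$ be a function near $y\in Y$. If $dg(y)\notin SS(A)$, then the vanishing cycles $R\Phi_g(A)_y$ are zero. If $A$ is perverse and $y$ is an isolated point of $\{dg\in SS(A)\}$, then they are nonzero, by the Milnor formula.
\item $CC(A\boxtimes B)=CC(A)\times CC(B)$.
\end{enumerate}

\begin{theorem}[Abe \cite{Abe}]\label{thm:Abe}
If $h\colon Y'\to Y$ is a proper morphism of smooth varieties and $A'\in D^b_c(Y',\Lambda)$, then
\[
CC(Rh_*A')=\pr_*\,dh^!\,CC(A')\quad\text{in } A_{\dim Y}\big(h_\circ SS(A')\big).
\]
\end{theorem}

Suppose that a torus $T$ acts on $Y$ and that $A$ is an equivariant perverse sheaf. Applying (S3) to the action and the projection $T\times Y\to Y$, we see that \emph{the vector fields of the action annihilate $SS(A)$}.

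If $h$ is finite and equivariant, and $A'$ is an equivariant perverse sheaf, then Theorem \ref{thm:Abe} also holds in the equivariant Chow group $A^T_{\dim Y}(h_\circ SS(A'))$ of \cite{EG}. To see this, apply the theorem to $(Y'\times E)/T\to(Y\times E)/T$, where $E=(\bA^b\setminus0)^{\dim T}$ and $b\gg0$. The cotangent bundle of $(Y\times E)/T$ pulls back to the subbundle of $T^*Y\times T^*E$ annihilated by the action, and likewise for $Y'$. Both subbundles have corank $\dim T$, and one is the inverse image of the other under $dh$, so the Gysin maps agree. By (S3), the cycles and supports that occur are the products of the original ones with the zero section of $T^*E$.

\subsection{Chern classes of conic cycles}\label{ss:chern}

Let $\Gm$ scale a rank $n$ bundle $E$ on $X$. The equivariant restriction of a conic $n$-cycle $C$ to the zero section has the form $\sum_i c_i^E(C)t^i$ with $c_i^E(C)\in A_i(X)$, where $t$ is the equivariant parameter. These are the classes of \cite[Section 2.2]{MRWW}. The class $c_0^E(C)$ is the ordinary intersection with the zero section.

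Let $\phi\colon E'\to E$ be a map of rank $n$ bundles. It takes the zero section to the zero section, so $\phi^!$ always preserves $c_0$. If $\dim\phi^{-1}|C|\le n$, then $\phi^!C$ is a cycle, the same in the equivariant and ordinary theories, and $c^{E'}_*(\phi^!C)=c^E_*(C)$.

\subsection{Sheaves in families. A base change formula}

Let $f\colon Y\to S$ be a smooth morphism with $S$ smooth and connected. Given $S'\to S$ with $S'$ smooth, let $A_{S'}$ denote the pullback of $A[\dim S'-\dim S]$ to $Y\times_SS'$. We abbreviate ``universally locally acyclic over $S$'' to ULA. The following facts are in \cite[1.6--1.12]{HS}.

\begin{enumerate}[(U1)]
\item The ULA property is preserved by base change, smooth pullback, proper direct image, perverse cohomology and perverse subquotients. If $A$ is ULA and perverse, so is $A_{S'}$. A ULA complex that vanishes on the generic fiber is zero. Hence a ULA perverse sheaf is the middle extension of its restriction over any dense open subset of $S$.
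\item Let $P$ be a variety, and let $V\supset k$ be a valuation ring with algebraically closed fraction field $\Omega$. Every constructible complex on $P_\Omega$ extends to a ULA complex on $P_V$. The extension comes from a ULA complex on $P_R$ for some finitely generated $k$-subalgebra $R\subset V$.
\end{enumerate}

We say that $A$ is \emph{transversal over $S$} if $SS(A)$ contains no nonzero covector pulled back from $S$. In that case $A$ is ULA \cite{Be,S17}, every base change $Y\times_SS'\to Y$ is noncharacteristic, and $A_{S'}$ is transversal over $S'$ by (S3). The dimension condition in (S3) may fail for such a base change. The next lemma provides a substitute.

\begin{lemma}\label{lem:bc}
Let a torus $T$ act on $Y$, and diagonally on $\bA^a$ and $\bA^{a'}$. Let $(z_1,\dots,z_a)\colon Y\to\bA^a$ be smooth and equivariant, and let $H\subset T^*Y$ be an invariant subbundle complementary to $\langle dz_1,\dots,dz_a\rangle$. Let $A$ be an equivariant perverse sheaf with $\Sigma=SS(A)\subset H$.

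Let $\kappa\colon\bA^{a'}\to\bA^a$ be an equivariant morphism, let $h\colon Y'\to Y$ be its base change, and regard $h^*H$ as a subbundle of $T^*Y'$. Then $A'=A_{\bA^{a'}}$ is perverse, $SS(A')\subset\Sigma'\coloneqq\Sigma\times_YY'$, and
\[
CC(A')=\kappa^!\,CC(A)\quad\text{in } A^T_{\dim Y'}(\Sigma').
\]
\end{lemma}

\begin{proof}
Only the last formula needs proof. Factor $\kappa$ as its graph followed by a projection. The projection is covered by (S3). In the semi-invariant coordinates $(z',z-\kappa(z'))$, the graph is an intersection of coordinate hyperplanes. So we may assume that $\kappa$ is the inclusion of $\{z_1=0\}$.

Let $\varpi\colon\widetilde Y\to Y$ be the cover $w^\ell=z_1$. The action lifts to $\widetilde Y$ if we let $T$ act through its $\ell$-th power map, which does not change rational equivariant Chow groups. Since $\Lambda$ has characteristic $\ell$, the local system $\varpi_*\Lambda$ on $\{z_1\neq0\}$ is unipotent. Hence $[\varpi_*\varpi^*A]=\ell[A]+(\ell-1)[h_*A']$ in the Grothendieck group, and
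\[
CC(\varpi_*\varpi^*A)=\ell\, CC(A)+(\ell-1)\,CC(A')\times\langle dz_1\rangle .
\]
On the other hand, $CC(\varpi^*A)$ is the flat pullback of $CC(A)$ to $\varpi^*H$, by (S3). For $\eta\in H$ we have
\[
d\varpi\Big(\eta+\sum_i\sigma_idz_i\Big)=\eta+\ell w^{\ell-1}\sigma_1\,dw+\sum_{i>1}\sigma_idz_i .
\]
Thus $d\varpi^!CC(\varpi^*A)$ is the intersection of $\varpi^*CC(A)\times\langle dz_1\rangle$ with the divisor of $w^{\ell-1}\sigma_1$. Theorem \ref{thm:Abe} now gives
\[
CC(\varpi_*\varpi^*A)=\ell\, CC(A)+(\ell-1)\,\kappa^!CC(A)\times\langle dz_1\rangle
\]
in $A^T_d\big(\Sigma\cup(\Sigma'\times\langle dz_1\rangle)\big)$, where $d=\dim Y$. As $\dim\Sigma=d$, all rational equivalences of $d$-cycles on this union take place in its second member. So the group $A^T_{d-1}(\Sigma')=A^T_d(\Sigma'\times\langle dz_1\rangle)$ injects into that of the union. Comparing the two expressions proves the lemma.
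\end{proof}

We shall also use de Jong's alterations \cite{dJ}, flattening \cite{RG}, and the \emph{reduced fiber theorem} \cite[Theorem 2.1$'$]{BLR}, in the form of \cite[Theorem 3.5.5]{Tem}. It says that if $W\to S$ is dominant with geometrically reduced generic fiber, then there are an alteration $S'\to S$ and a finite morphism $W'\to W\times_SS'$, inducing an isomorphism of generic fibers, such that $W'\to S'$ is flat with geometrically reduced fibers.

\section{Singular supports and torus degenerations}\label{sec:trans}

Let $T$ be a torus with cocharacter lattice $N$. Let $K$ be a perverse sheaf on a smooth connected projective $T$-variety $P$, and let $\gamma\colon S\dashrightarrow T$ be a rational map from a smooth connected variety. Over the domain of $\gamma$, the pullback of $K[\dim S]$ under $(y,s)\mapsto\gamma(s)y$ differs from a constant family by an automorphism over the base. It is therefore perverse and transversal. Let $K_\gamma$ be its middle extension to $P\times S$.

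If $\Xi$ is a set of characters of $T$, we call $v_1,\dots,v_a\in N$ \emph{$\Xi$-compatible} when no element of $\Xi$ takes both a positive and a negative value on them. The aim of this section is the following result.

\begin{theorem}\label{thm:trans}
Let $T$ act linearly on $\bP^e$, and let $K$ be a perverse sheaf on $\bP^e$. There are a finite set $\Xi$ of characters and an integer $m_0\ge1$ with the following property. If $v_1,\dots,v_a$ are $\Xi$-compatible, $m$ is a positive multiple of $m_0$, and
\begin{equation}\label{eq:gamma}
\gamma\colon\bA^a\dashrightarrow T,\qquad\gamma(z)=v_1(z_1)^m\cdots v_a(z_a)^m,
\end{equation}
then $K_\gamma$ is transversal over $\bA^a$.
\end{theorem}

We first obtain a weaker property. Call $\gamma$ \emph{good} for $(P,K)$ if $K_\gamma$ is ULA, and is transversal over $S$ on an open subset of $P\times S$ that meets every fiber. This is \'etale local on $S$. We shall use two observations.
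\begin{enumerate}[(a)]
\item If $K_\gamma$ is ULA, $S'$ is smooth and connected, and the image of $\kappa\colon S'\to S$ meets the domain of $\gamma$, then $K_{\gamma\kappa}=(K_\gamma)_{S'}$ by (U1). So such base changes preserve goodness and transversality.
\item Multiplying $\gamma$ by a morphism $S\to T$ changes $K_\gamma$ by an $S$-automorphism of $P\times S$.
\end{enumerate}

\begin{lemma}\label{lem:alt}
Given finitely many pairs $(P,K)$, there is a smooth projective alteration $\delta\colon S\to(\bP^1)^{\dim T}\supset T$ that is good for all of them.
\end{lemma}

\begin{proof}
Start with $S=(\bP^1)^{\dim T}$. By (a) we can treat the pairs and the two conditions in turn, replacing $S$ by a smooth projective alteration each time.

We first make $K_\delta$ ULA. Let $\Omega$ be an algebraic closure of $k(S)$, and apply (U2) to the geometric generic fiber of $K_\delta$ and to each valuation ring of $\Omega/k$. The Zariski--Riemann space is quasi-compact, so among the resulting algebras $R$ there are finitely many $R_i$ such that every valuation ring contains one of them. After an alteration, $k(S)$ contains the $R_i$, the identifications of generic fibers are defined over $k(S)$, and chosen generators of the $R_i$ define morphisms $S\to\bP^1$. Every point of $S$ is the center of a valuation, so the open sets $S_i$ on which the generators of $R_i$ are regular cover $S$. Over $S_i$ we have a ULA complex with the same generic fiber as $K_\delta$. By (U1) it is perverse and equal to $K_\delta$.

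By (U1) again, the constituents of $K_\delta$ are now the sheaves $M_\delta$, with $M$ a constituent of $K$. So we may assume that $K$ is simple. If its support is not $P$, we flatten the support of $K_\delta$ over $S$. Then $K_\delta$ vanishes on an open set meeting every fiber.

Otherwise $K$ is generically a shifted irreducible local system. As $\Lambda$ is finite, this local system is a subquotient of $\varpi_*\Lambda$ on a dense open set, for some finite generically \'etale cover $\varpi\colon W\to P$ with $W$ normal. The map $(w,s)\mapsto(\delta(s)^{-1}\varpi(w),s)$ extends by normalization to a finite morphism $\mathcal W\to P\times S$. By the reduced fiber theorem we may assume that $\mathcal W\to S$ is flat with geometrically reduced fibers. Its nonsmooth locus then has fibers of dimension less than $\dim P$. So the complement $O\subset P\times S$ of the image of that locus meets every fiber. Over $O$, the direct image of $\Lambda_{\mathcal W}[\dim\mathcal W]$ is perverse, and it is transversal by (S2). The simple perverse sheaf $K_\delta|_O$ is one of its constituents, since this is so generically. Hence $K_\delta|_O$ is transversal.
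\end{proof}

\begin{lemma}\label{lem:toric}
Given finitely many pairs $(P,K)$, there are a finite set $\Xi$ and an integer $m_0$ such that every map \eqref{eq:gamma} with $\Xi$-compatible $v_i$ and $m_0\mid m$ is good for all of them.
\end{lemma}

\begin{proof}
Take $\delta$ as in Lemma \ref{lem:alt}. We may assume that the complement of $\delta^{-1}(T)$ is a simple normal crossing divisor $\bigcup E_j$. Define $w_j\in N$ by $\langle\chi,w_j\rangle=\ord_{E_j}\delta^*\chi$. Near a point that lies on $E_j$ exactly for $j\in J$, we have
\begin{equation}\label{eq:delta}
\delta=\delta_0\prod_{j\in J}w_j(t_j),
\end{equation}
where $t_j$ is an equation of $E_j$ and $\delta_0$ is a morphism to $T$. When $E_J=\bigcap_{j\in J}E_j$ is nonempty, let $c_J\subset N_{\mathbb R}$ be the cone spanned by the $w_j$ with $j\in J$.

These cones cover $N$. Indeed, for $v\in N$ the point $v(t)\in T\big(k((t))\big)$ lifts to $S$ over a finite extension of $k((t))$. The lift extends over the valuation ring because $S$ is proper, and \eqref{eq:delta} shows that a positive multiple of $v$ lies in some $c_J$.

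Choose $\Xi$ so that each $c_J$ is an intersection of half-spaces $\{\chi\ge0\}$ with $\chi\in\Xi$. By Gordan's lemma, choose $m_0$ so that $m_0(c_J\cap N)\subset\sum_{j\in J}\mathbb Nw_j$ for all $J$. If the $v_i$ are $\Xi$-compatible, then a cone $c_J$ containing $\sum v_i$ contains each $v_i$. Write $mv_i=\sum_{j\in J}b_{ij}w_j$ with $b_{ij}\in\mathbb N$, and remove from $J$ those $j$ for which all $b_{ij}$ vanish.

Pick a point of $E_J$ on no other component, with local coordinates $(t_j)_{j\in J}$ and $t'$. The equations $t_j=\prod_iz_i^{b_{ij}}$ and $t'=0$ define a map $\kappa$ from an \'etale neighborhood of $0\in\bA^a$ to $S$, and $\delta\kappa=(\delta_0\kappa)\cdot\gamma$. By (a) and (b), $\gamma$ is good near the origin. The translates of this neighborhood by $\Gm^a$ cover $\bA^a$, and a translation multiplies $\gamma$ by a constant. So $\gamma$ is good everywhere.
\end{proof}

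\begin{proof}[Proof of Theorem \ref{thm:trans}]
For $0\le b\le e$, let $G_b$ be the Grassmannian of linear subspaces of codimension $b$ in $\bP^e$. Let $Q_b\subset\bP^e\times G_b$ be the incidence variety, with its smooth projections $\pr_1$ and $\pr_2$. Choose $\Xi$ and $m_0$ by applying Lemma \ref{lem:toric} to $K$ and to all perverse cohomology sheaves of the complexes $K^b=R\pr_{2*}\pr_1^*K$.

Put $S=\bA^a$, and keep the notation $\pr_i$ after taking products with $S$. The complex $\mathcal R^b=R\pr_{2*}\pr_1^*K_\gamma$ on $G_b\times S$ is ULA. Since $Q_b$ is $T$-invariant, (U1) shows that its perverse cohomology sheaves are the $({}^pH^iK^b)_\gamma$. Hence $\mathcal R^b$ is transversal on an open set meeting every fiber.

For $(z,\sigma)\in T^*S$, consider the closed set
\[
B_{z,\sigma}=\{y\in\bP^e\mid (y,z;0,\sigma)\in SS(K_\gamma)\}.
\]
We must show that it is empty when $\sigma\ne0$. The sheaf $K_\gamma$ is equivariant for the action $\lambda(y,z)=(\gamma(\lambda)^{-1}y,\lambda z)$ of $\Gm^a$. So $B_{z,\sigma}\neq\emptyset$ implies that $z_i\sigma_i=0$ for all $i$. These equations define a subset of $T^*S$ of dimension $a$.

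Suppose that some $B_{z,\sigma}$ with $\sigma\neq0$ is nonempty. Let $b$ be the largest dimension of such a set, attained at $(z^0,\sigma^0)$. Put $d=\dim G_b+a$ and
\[
C=\pr_{2\circ}\pr_1^\circ SS(K_\gamma)\subset T^*(G_b\times S).
\]
We claim that $\dim(C\cap\{\sigma\ne0\})\le d$. A point $(L,z;\eta,\sigma)$ of $C$ comes from a point $(y,z;\xi,\sigma)\in SS(K_\gamma)$ with $y\in L$ and $\pr_2^*\eta=\pr_1^*\xi$. This equation determines $\eta$, and forces $\xi$ to vanish on $T_yL$. If $\xi\ne0$, then $(y,z;\xi,\sigma)$ depends on at most $e+a$ parameters, and the conditions on $L$ have codimension $e$ (or cannot be met, if $b=0$). If $\xi=0$ and $\sigma\neq0$, it depends on at most $a+b$ parameters, and the condition $y\in L$ has codimension $b$. This proves the claim.

Choose $L\in G_b$ general. Then $L\cap B_{z^0,\sigma^0}$ is finite and nonempty, and $\mathcal R^b$ is transversal near $o=(L,z^0)$. Identify a neighborhood of $o$ with $\bA^d$, with coordinates $t_i$ centered at $o$. Let $g$ be the linear form with $dg(o)=(0,\sigma^0)$ plus a general combination of the monomials of degrees two and three. At any point $o'\ne o$, the differential $dg(o')$ is a surjective affine function of the coefficients. Indeed, if $t_1(o')\ne0$, say, then the differentials of $t_1^2(t_i-t_i(o'))$ span the cotangent space at $o'$. By the claim and a dimension count, $dg$ meets $C\cap\{\sigma\ne0\}$ over only finitely many points. Since $\sigma^0\neq0$, it meets $C$ only at $o$ in a neighborhood of $o$.

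Consequently, near $\pr_2^{-1}(o)$ the differential of $g\circ\pr_2$ lies in $SS(\pr_1^*K_\gamma)$ exactly at the points of $L\cap B_{z^0,\sigma^0}$. The complex $\pr_1^*K_\gamma$ is perverse up to shift, so by (S4) its vanishing cycles are supported at these finitely many points and are nonzero there. Proper base change gives $R\Phi_g(\mathcal R^b)_o\ne0$. Thus $dg(o)=(0,\sigma^0)$ lies in $SS(\mathcal R^b)$, which contradicts transversality at $o$.
\end{proof}

\section{Characteristic cycles and the root construction}\label{sec:root}

We now construct $CC^{\log}$ and prove Theorem \ref{thm:main}. Write $D=\sum_{i=1}^rD_i$, where the smooth divisors $D_i$ are allowed to be disconnected or empty. Let $\bL_i$ be the total space of $\mathcal O_X(D_i)$, and let $s_i$ be its canonical section. For $m\ge1$, define
\[
\oY_m=\{(z,u)\in\bA^r\times(\bL_1\times_X\dots\times_X\bL_r)\mid z_i^mu_i=s_i\text{ for all }i\},
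\]
and let $Y_m\subset\oY_m$ be the open set where all $u_i$ are nonzero. The torus $T=\Gm^r$ acts by $\lambda(z,u)=(\lambda z,\lambda^{-m}u)$. We denote both projections to $X$ by $q$.

Near a point that lies on $D_i$ exactly for $i\in I$, choose coordinates $(x_i)_{i\in I}$ and $y$ on $X$. Trivialize the $\bL_i$ so that $s_i=x_i$ for $i\in I$ and $s_i=1$ otherwise. Then $z$, $(u_i)_{i\in I}$ and $y$ are \'etale coordinates on $\oY_m$, and $x_i=z_i^mu_i$. Thus $q$ is flat and $\oY_m\to\bA^r$ is smooth. The relative cotangent bundle of $Y_m/\bA^r$ is $q^*T^*(X,D)$. Over $T\subset\bA^r$, the spaces $\oY_m$ and $Y_m$ are $X\times T$ and $U\times T$.

When $p\mid m$, we have $dx_i=z_i^mdu_i$. The forms pulled back from $\bL_1\times_X\dots\times_X\bL_r$ then span an invariant subbundle
\[
H=\langle du_i,dy\rangle\subset T^*\oY_m
\]
complementary to $\langle dz_1,\dots,dz_r\rangle$. The pullback of $\phi$ factors as
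\begin{equation}\label{eq:factor}
q^*T^*X\xrightarrow{\ \psi\ }H\xrightarrow{\ \theta\ }q^*T^*(X,D),
\end{equation}
where $\psi=dq$, $\theta(du_i)=u_i\,d\log x_i$ and $\theta(dy)=dy$. The map $\psi$ is an isomorphism over $X\times T$. The map $\theta$ is an isomorphism over $Y_m$, and we use it there as an identification.

\begin{lemma}\label{lem:descent}
Let $\Theta$ be a scheme over $X$. Flat pullback $q^*$ identifies cycles on $\Theta$ with invariant cycles on $\Theta\times_XY_m$, respecting effectivity. Moreover $q^*\colon A_*(\Theta)\to A^T_{*+r}(\Theta\times_XY_m)$ is injective.
\end{lemma}

\begin{proof}
The map $Y_m\to X$ is flat and surjective, and each fiber is a single orbit as a set. This gives the first assertion. Let $\bL^\times$ be the fiber product of the complements of the zero sections in the $\bL_i$. The equivariant map $Y_m\to\bL^\times$ is finite and flat of degree $m^r$, so pullback along it is injective. Finally, with equivariant parameters $\tau_i$,
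\[
A^T_*(\Theta\times_X\bL^\times)=A_*(\Theta)[\tau_1,\dots,\tau_r]/(D_i-m\tau_i)_{i}=A_*(\Theta)
\]
up to the shift of degree.
\end{proof}

\begin{definition}\label{def:stable}
For a perverse sheaf $\sF$ on $U$, let $\sF_m$ be the middle extension of $q^*\sF[r]$ from $U\times T$ to $Y_m$. We call $\sF$ \emph{$m$-stable on $X$} if $p\mid m$ and $SS(\sF_m)\subset H$. In that case $CC(\sF_m)=q^*Z$ for a unique effective conic $n$-cycle $Z$ in $T^*(X,D)$, which we call the \emph{stable cycle} of $\sF$.
\end{definition}

A \emph{log modification} is a proper morphism $\pi\colon(X',D')\to(X,D)$ of simple normal crossing pairs that is an isomorphism over $U$, with $D'=\pi^{-1}(D)_{\rm red}$, and that induces an isomorphism $\pi^*T^*(X,D)\cong T^*(X',D')$. We also write $\pi$ for the proper map $T^*(X',D')\to T^*(X,D)$. A \emph{model} is a log modification obtained by successively blowing up intersections of boundary divisors. Every monomial ideal becomes invertible on some model \cite{Gow}. Applying this to the successive centers, we see that any two models are dominated by a third.

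For a log modification, write $\pi^*D_i=\sum_{j=1}^{r'}a_{ij}D'_j$, and mark the objects attached to $X'$ with primes. If $m\mid m'$, the formulas
\[
z_i=\prod_j (z'_j)^{a_{ij}m'/m},\qquad u_i=\prod_j(u'_j)^{a_{ij}}
\]
define a map $\kappa\colon\bA^{r'}\to\bA^r$ and a $T'$-equivariant map
\begin{equation}\label{eq:etale}
Y'_{m'}\longrightarrow Y_m\times_{\bA^r}\bA^{r'}.
\end{equation}
The latter is \'etale, since both sides are smooth over $\bA^{r'}$ and it induces an isomorphism of relative cotangent bundles.

\begin{proposition}\label{prop:exist}
Every perverse sheaf $\sF$ on $U$ is $m$-stable on some model, for some $m$.
\end{proposition}

\begin{proof}
Cover $X$ by finitely many affine open sets $V$ on which the $\bL_i$ are trivial. For each $V$, choose a closed embedding $(s_1,\dots,s_r,y)\colon V\to\bA^r\times\bA^{e-r}$. Let $T$ act on $\bP^e\supset\bA^e$ by scaling the first $r$ coordinates. The extension by zero $K$ of $\sF|_{U\cap V}$ to $\bP^e$ is perverse, because $U\cap V$ is affine. Choose $\Xi\subset\mathbb Z^r$ and $m=m_0$ as in Theorem \ref{thm:trans}, for all $V$ at once.

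Write each $\chi\in\Xi$ as the difference $\chi^+-\chi^-$ of its positive and negative parts. Take a model $X'$ on which all the ideals
\[
\mathcal O_X\Big(-\sum\chi_i^+D_i\Big)+\mathcal O_X\Big(-\sum\chi^-_iD_i\Big)
\]
become invertible, and put $v_j=(a_{ij})_i\in N$. Then $(v_j)_{j\in J}$ is $\Xi$-compatible whenever $\bigcap_{j\in J}D'_j\neq\emptyset$.

Let $\gamma(z')=\prod_jv_j(z'_j)^m$. Over $V$, the target of \eqref{eq:etale}, with $m'=m$, is
\[
\{(u,y,z')\in\Gm^r\times\bA^{e-r}\times\bA^{r'}\mid(\kappa(z')^mu,y)\in V\}.
\]
This is closed in an open subset of $\bP^e\times\bA^{r'}$. On that open subset $K_\gamma$ is supported on it, and $K_\gamma$ pulls back to $\sF'_m$ under \eqref{eq:etale}.

Consider a point of $Y'_m$, and let $J$ be the set of $j$ with $z'_j=0$ there. Then $\bigcap_{j\in J}D_j'\ne\emptyset$. Near the image of the point in $\bA^{r'}$, the map $\gamma$ is the product of $\prod_{j\in J}v_j(z'_j)^m$ and a morphism to $T$. By Theorem \ref{thm:trans}, observations (a) and (b), and (S2), the sheaf $\sF'_m$ is transversal over $\bA^{r'}$.

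Finally, $Y'_{pm}\to Y'_m$ is the base change of the map $(z'_j)\mapsto(z_j'^{\,p})$. By (U1), $\sF'_{pm}$ is the pullback of $\sF'_m$. Every covector on $Y'_m$ pulls back into $H'$, so (S3) shows that $\sF$ is $pm$-stable on $X'$.
\end{proof}

\begin{proposition}\label{prop:indep}
Suppose that $\sF$ is $m$-stable on $X$, with stable cycle $Z$. Let $\pi\colon X'\to X$ be a log modification and let $m\mid m'$. Then $\sF$ is $m'$-stable on $X'$, and its stable cycle $Z'$ satisfies $\pi_*Z'=Z$.
\end{proposition}

\begin{proof}
Let $h\colon Y'_{m'}\to Y_m$ be induced by \eqref{eq:etale}. By (U1), $\sF'_{m'}=h^*\sF_m[r'-r]$. Apply Lemma \ref{lem:bc} with the torus $T'$, and pull back by the \'etale map \eqref{eq:etale}. We find that $\sF$ is $m'$-stable on $X'$, that $|Z'|\subset\pi^{-1}|Z|$, and that
\[
q'^*Z'=h^!q^*Z=q'^*\pi^!Z\quad\text{in }A_*^{T'}\big(\pi^{-1}|Z|\times_{X'}Y'_{m'}\big).
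\]
By Lemma \ref{lem:descent}, $Z'=\pi^!Z$ in $A_n(\pi^{-1}|Z|)$. Since $\pi$ is proper and birational, the projection formula gives $\pi_*Z'=Z$ in $A_n(|Z|)$. This is the group of $n$-cycles on $|Z|$.
\end{proof}

\begin{definition}\label{def:CClog}
For $\sF$ perverse, choose a model $\pi\colon X'\to X$ on which $\sF$ is $m$-stable for some $m$, with stable cycle $Z'$. Set $CC^{\log}(\sF)=\pi_*Z'$.
\end{definition}

By Proposition \ref{prop:indep}, this depends neither on $m$ nor on the model. Taking $\pi=\mathrm{id}$ there shows that it does not depend on how the components of $D$ are grouped into the $D_i$ either. Although $\pi$ may contract components of $Z'$, nothing is lost from the support.

\begin{lemma}\label{lem:pure}
In Definition \ref{def:CClog}, $\pi(|Z'|)=|CC^{\log}(\sF)|$.
\end{lemma}

\begin{proof}
On $Y'_m$ we have $q'^*D'_j=m\{z'_j=0\}$. By Lemma \ref{lem:bc}, the intersection of $q'^*Z'$ with $\{z'_j=0\}$ is represented by the characteristic cycle of an equivariant perverse sheaf, which is effective and invariant. By Lemma \ref{lem:descent}, each class $D'_j\cdot Z'\in A_{n-1}(|Z'|)$ is therefore effective.

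As $X'$ is a model, there is an effective divisor $E$ supported on $D'$ such that $-E$ is $\pi$-ample. Let $\xi$ be the generic point of an irreducible component of $\pi(|Z'|)$, of dimension $n-d$. The fiber $Z'_\xi$ is a nonzero effective $d$-cycle on a projective scheme over $k(\xi)$. If $d\geq1$, then
\[
0<(-E)^d\cdot Z'_\xi=-(-E)^{d-1}\cdot(E\cdot Z')_\xi\le0,
\]
which is absurd. So $d=0$, and the closure of $\xi$ occurs in $\pi_*Z'$.
\end{proof}

We turn to the comparison with $CC(j_!\sF)$. In the next three statements, $\sF$ is $m$-stable on $X$ with stable cycle $Z$. We drop the index $m$ from $Y_m$ and $\oY_m$, and put $\Sigma=|Z|$ and $\Theta=\phi^{-1}\Sigma$. Let $\oF$ be the extension by zero of $\sF_m$ to $\oY$. It is an equivariant perverse sheaf that interpolates between the two sides of our formula: it equals $\sF_m$ on $Y$, and $j_!\sF\boxtimes\Lambda[r]$ on $X\times T$.

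\begin{lemma}\label{lem:support}
$SS(\oF)$ is contained in $H$, and $\theta$ maps it into $\Sigma\times_X\oY$. In particular, $SS(j_!\sF)\subset\Theta$.
\end{lemma}

\begin{proof}
We may assume that the $\bL_i$ are trivial. Let
\[
W=\{(x,z,w,u')\in X\times\bA^r\times\bA^r\times\Gm^r\mid(z_iw_i)^mu'_i=s_i(x)\}
\]
be the base change of $Y$ by the multiplication map $\bA^{2r}\to\bA^r$. Its cotangent bundle is the direct sum of the pullback of $T^*(X,D)$ and $\langle dz,dw\rangle$. Let $A$ be the pullback of $\sF_m[r]$ to $W$, and let $A_!$ be the extension by zero of its restriction to $\{w_1\cdots w_r\ne0\}$. Then $A_!$ is an iterated extension of shifts of the restrictions of $A$ to intersections of the divisors $\{w_i=0\}$. These restrictions are base changes of $\sF_m$, so (S2) and (S3) give
\[
SS(A_!)\subset(\Sigma\times_XW)+\langle dw\rangle .
\]

Consider the finite map $\rho\colon W\to\oY\times\Gm^r$ that sends $(x,z,w,u')$ to $\big((x,z,w^mu'),u'\big)$. By the equivariance of $\sF_m$, we have $A_!\cong\rho^*(\oF\boxtimes\Lambda[r])$. Over $Y\times\Gm^r$, the sheaf $\rho_*\Lambda$ is a local system containing $\Lambda$. Extension by zero from this open set is exact for perverse sheaves, so $\oF\boxtimes\Lambda[r]$ is a perverse subsheaf of $\rho_*A_!$.

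Now let $\eta+\sum\sigma_idz_i\in SS(\oF)$, with $\eta\in H$. By (S1)--(S3), its pullback to some point of $W$ lies in $SS(A_!)$. Since $du_i$ pulls back to $u_i\,d\log u_i'=u_i\,d\log x_i$, this pullback is $\theta(\eta)+\sum\sigma_idz_i$. Hence $\sigma=0$ and $\theta(\eta)\in\Sigma$. The last assertion follows by restricting to $X\times T$.
\end{proof}

By Lemma \ref{lem:support} and \eqref{eq:factor}, we can form the class
\[
\alpha=\psi^!\,CC(\oF)\in A^T_{n+r}(\Theta\times_X\oY).
\]

\begin{lemma}\label{lem:vanish}
For each $i$, the intersection of $\alpha$ with the divisor $V=\{z_i=0\}\subset\oY$ is zero in $A^T_*(\Theta\times_XV)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bc}, this intersection is $\psi^!CC(A)$, where $A$ is the perverse sheaf $\oF|_V[-1]$. The divisor $V$ is the total space of an equivariant line bundle $\mathcal N$ on $V_0=\{z_i=u_i=0\}$, with fiber coordinate $u_i$. Let $\nu\colon V\to V_0$ be the projection and $o\colon V_0\to V$ the zero section. The $i$-th factor of $T$ fixes $V_0$ and scales the fibers with weight $-m$. The sheaf $A$ is equivariant, and $o^*A=0$.

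Locally on $V_0$, write $V=V_0\times\bA^1$, and let $[m]$ be the $m$-th power map of $\Gm$. By equivariance, $[m]^*A\cong A_1\boxtimes\Lambda[1]$ on $V_0\times\Gm$, with $A_1$ perverse. So on this open set $A$ is a perverse subsheaf of $A_1\boxtimes[m]_*\Lambda[1]$. After enlarging $\Lambda$, its constituents there have the form $M\boxtimes\mathcal K[1]$, with $\mathcal K$ tame of rank one. The extension by zero of $\mathcal K[1]$ has characteristic cycle $[T^*_{\bA^1}\bA^1]+[T^*_0\bA^1]$. By (S5), there is a cycle $C$ in $T^*V_0$ such that
\[
CC(A)=C_1+C_2,
\]
where $C_1$ is the pullback of $C$ to $\nu^*T^*V_0\subset T^*V$, and $C_2$ is its inverse image under $T^*V|_{V_0}\to T^*V_0$. The cycle $C$ is determined by the restriction of $CC(A)$ to $V\setminus V_0$. It is therefore globally defined and invariant.

Let $H_0\subset T^*V_0$ be the image of $H$. Then $C$ lies in $H_0$, and there is an exact sequence
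\[
0\to\nu^*H_0\to H|_V\to\nu^*\mathcal N^\vee\to0.
\]
As $q|_V$ factors through $\nu$, the map $\psi|_V$ is the pullback of a map $\psi_0\colon q^*T^*X|_{V_0}\to H_0$, followed by the inclusion of $\nu^*H_0$. Put $\epsilon=\psi_0^!C\in A_*^T(\Theta\times_XV_0)$. The cycle $C_1$ lies in the divisor $\nu^*H_0$ of $H|_V$, whereas $C_2$ meets this divisor properly, in the cycle $o_*C$. Therefore
\[
\psi^!C_1=c_1^T(\mathcal N^\vee)\cap\nu^*\epsilon,\qquad
\psi^!C_2=o_*\epsilon=c_1^T(\mathcal N)\cap\nu^*\epsilon ,
\]
and these add up to zero.
\end{proof}

\begin{proposition}\label{prop:compare}
We have $CC(j_!\sF)=\phi^!Z$ in $A_n(\Theta)$.
\end{proposition}

\begin{proof}
Put $\beta=CC(j_!\sF)$ and $O_i=\{z_{i+1}\cdots z_r\ne0\}\subset\oY$. We show by induction on $i$ that $\alpha=q^*\beta$ over $O_i$. This holds over $O_0=X\times T$ by (S3).

Suppose that it holds over $O_{i-1}$. Take $V$ and $V_0$ as in Lemma \ref{lem:vanish}, intersected with $O_i$, so that $O_{i-1}=O_i\setminus V$. By the localization sequence, the restriction of $\alpha-q^*\beta$ over $O_i$ is the direct image of a class $\zeta\in A^T_*(\Theta\times_XV)$. The $i$-th factor $T_i$ of $T$ acts trivially on $V_0$, so
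\[
A_*^T(\Theta\times_XV)\cong A_*^{T/T_i}(\Theta\times_XV_0)[\tau_i].
\]
The normal bundle of $V$ is trivial of weight $\tau_i$. Intersecting with $V$ and using Lemma \ref{lem:vanish}, we obtain
\[
\tau_i\,\zeta=-V\cdot q^*\beta .
\]
The class $V\cdot q^*\beta$ is the flat pullback of $D_i\cdot\beta$ along $V\to V_0\to D_i$. As a polynomial in $\tau_i$ it is therefore constant. It follows that $\zeta=0$, which completes the induction.

Thus $\alpha=q^*\beta$ over $O_r=\oY$. Over $Y$ we also have $\alpha=q^*\phi^!Z$, by \eqref{eq:factor} and Definition \ref{def:stable}. Lemma \ref{lem:descent} gives $\beta=\phi^!Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) If a perverse sheaf $\sF$ is $m$-stable on a model, then $\sF_m$ is ULA over the affine space of the $z_i$. By (U1), its constituents are the sheaves $M_m$, for $M$ a constituent of $\sF$, with the same multiplicities. So each $M$ is $m$-stable, and $CC^{\log}$ is additive on perverse sheaves. We extend it to $D^b_c(U,\Lambda)$ by additivity. The other assertions of (1) are clear from the construction.

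(2) By additivity we may assume that $\sF$ is perverse. Take $\pi\colon X'\to X$ and $Z'$ as in Definition \ref{def:CClog}. By Lemma \ref{lem:support} and Proposition \ref{prop:compare}, the set $\Theta'=\phi'^{-1}|Z'|$ contains $SS(j'_!\sF)$, and $CC(j'_!\sF)=\phi'^!Z'$ in $A_n(\Theta')$. The composite $\phi'\circ d\pi$ is the pullback of $\phi$ to $X'$. So Lemma \ref{lem:pure} gives $\pi_\circ\Theta'\subset\Theta$. Since $j_!\sF=R\pi_*j'_!\sF$, we get $SS(j_!\sF)\subset\Theta$, and Theorem \ref{thm:Abe} yields
\[
CC(j_!\sF)=\pr_*\,d\pi^!\phi'^!Z'=\phi^!\pi_*Z'=\phi^!CC^{\log}(\sF)\quad\text{in }A_n(\Theta).
\]
Verdier duality $\mathbb D$ commutes with middle extension, so $CC^{\log}(\mathbb D\sF)=CC^{\log}(\sF)$ by (S1). As $Rj_*\sF=\mathbb Dj_!\mathbb D\sF$, the same conclusions hold for $Rj_*\sF$.

(3) This follows from (2) and Section \ref{ss:chern}, since $A_n(\Theta)$ is the group of $n$-cycles on $\Theta$ when $\dim\Theta\le n$.
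\end{proof}

\section{Applications and Examples}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:index}]
Apply Theorem \ref{thm:Abe} to the map from $X$ to a point; for projective $X$ this is \cite[Theorem 7.13]{S17}. It shows that $\chi(U,\sF)$ and $\chi_c(U,\sF)$ are the degrees of the classes $c_0$ of $CC(Rj_*\sF)$ and $CC(j_!\sF)$. By Theorem \ref{thm:main}(2), both classes equal $c_0(CC^{\log}(\sF))$.

For the second assertion, the zero section is a fiber of the proper map $\bP^n\times\bA^n\to\bA^n$. Its intersection number with an $n$-cycle is therefore the degree of that cycle over $\bA^n$. By Theorem \ref{thm:main}(1), $CC^{\log}(\Lambda_Z[d])$ is the closure of $T^*_ZU$ plus an effective cycle lying over $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The sheaf $\sF$ is self-dual, so $CC(Rj_*\sF)=CC(j_!\sF)$. Write the total Chern class of this cycle as $\sum n_i[\bP^i]$. The closure of $Z$ is the surface $x_3x_2^p=x_0x_1^p$, so $n_3=0$ and $n_2=p+1$.

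A general plane $\Pi$ satisfies both conditions of (S3); see \cite[Section 1.3]{S21}. By (S3) and the index formula, $\chi(\Pi,j_!\sF|_\Pi[-1])$ is the intersection number of $CC(j_!\sF)|_\Pi$ with the conormal bundle $\mathcal O_\Pi(-1)$ inside $T^*X|_\Pi$. With $h$ the hyperplane class, this is the degree of $h(1-h)^{-1}\cap\sum n_i[\bP^i]$. Hence
\[
n_1+n_2=-\chi(Z\cap\Pi).
\]
Use the coordinates $v=x_1/x_2$ and $x_2$ on $Z$. Then $Z\cap\Pi$ has equation
\[
a+dv^p+x_2(bv+c)=0
\]
with general $a,b,c,d$. The polynomial $a+dv^p$ has a single root. So $Z\cap\Pi$ is the projective $v$-line with four points removed, namely $0$, $\infty$, $-c/b$ and that root. Thus $n_1+n_2=2$, and $n_1=1-p$.

The bundle $T^*(X,D)=\bP^3\times\bA^3$ is trivial. The class $c_1$ of a conic $3$-cycle in it is the direct image of the intersection of its closure in $\bP^3\times\bP^3$ with $\bP^3\times L$, for a general line $L$. For an effective cycle this is a nonnegative multiple of $[\bP^1]$.
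\end{proof}

We close by computing $CC^{\log}$ in three classical situations. We write $[X]$ for the zero section.

\begin{example}[Tame local systems]
Let $\mathcal L$ be a local system on $U$ that is tame along $D$. By Abhyankar's lemma, $q^*\mathcal L$ extends to a local system on $Y_m$ when $m$ is sufficiently divisible. So $CC^{\log}(\mathcal L[n])=\rk\mathcal L\cdot[X]$, and \eqref{eq:main} holds for all $i$.
\end{example}

\begin{example}[Curves]
If $\sF$ is supported on a curve, then $\Theta|_D$ lies over finitely many points, so $\dim\Theta\le n$ and \eqref{eq:main} holds for all $i$. Suppose that $X$ is itself a curve and $\mathcal L$ is a local system on $U$. The coefficient of $T_x^*X$ in $CC(j_!\mathcal L[1])$ is $\rk\mathcal L+\mathrm{Sw}_x\mathcal L$ for $x\in D$. So the equality of cycles in Theorem \ref{thm:main} gives
\[
CC^{\log}(\mathcal L[1])=\rk\mathcal L\cdot[X]+\sum_{x\in D}\mathrm{Sw}_x\mathcal L\cdot[T^*_x(X,D)],
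\]
and Corollary \ref{cor:index} becomes the Grothendieck--Ogg--Shafarevich formula.
\end{example}

\begin{example}[Clean Artin--Schreier sheaves]
Let $f$ be a regular function on $U$ with polar divisor $R=\sum r_iD_i$, where all $r_i>0$. Let $\mathcal L$ be an associated rank one Artin--Schreier sheaf. Assume that $df$, as a section of $\Omega^1_X(\log D)(R)$, has no zero on $D$. It then spans a line subbundle $L\subset T^*(X,D)|_D$.

Take $m>2$ divisible by $p$. On $Y_m$, the form $d(q^*f)$ is a section of $H(q^*R)$ with no zero on the boundary. By \cite[Theorem 7.14]{S17}, the extension by zero of $q^*\mathcal L[n+r]$ has characteristic cycle $q^*\big([X]+\sum r_i[L|_{D_i}]\big)$. It is thus transversal, and hence equal to the middle extension. Therefore
\[
CC^{\log}(\mathcal L[n])=[X]+\sum_ir_i\,[L|_{D_i}],
\]
which is Kato's cycle \cite{Kato}. If no $r_i$ is divisible by $p$, then $L$ has nonzero residue along each $D_i$. In that case $\dim\Theta=n$, and \eqref{eq:main} holds for all $i$.
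\end{example}

\end{document}
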